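\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{Rmk}[prop]{Remark}
\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\eps{\varepsilon}
\def\vv{\langle v\rangle}
\def\un{\mathbf 1}
\def\cU{\mathcal U}
\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\cC{\mathcal C}
\def\cJ{\mathcal J}

\begin{document}
\title[From Boltzmann to compressible Navier-Stokes]{On the convergence of steady solutions from Boltzmann to compressible Navier-Stokes, far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard-sphere Boltzmann equation between two diffusely reflecting plates with arbitrary temperatures and arbitrary tangential velocities. For small Knudsen number $\eps$ we construct a stationary solution, and we prove that it lies within $O(\eps)$ of the local Maxwellian given by the compressible Navier-Stokes-Fourier system. It is unique among solutions obeying macroscopic bounds. When the plates are at rest we remove these bounds: there is exactly one stationary solution which is even in the tangential velocity, and it satisfies the nonlinear Fourier law, whatever the ratio of the two temperatures.
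\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the derivation of the viscous equations of gas dynamics from the Boltzmann equation, for a gas which is far from every global equilibrium. The formal answer is due to Hilbert~\cite{Hilbert}, Chapman and Enskog~\cite{CC}. To first order in the mean free path, the stress and the heat flux obey the laws of Newton and Fourier, with coefficients depending on the temperature.

Most rigorous results belong to one of two groups. In the first one, which starts with Nishida~\cite{Nishida} and Caflisch~\cite{Caflisch}, the limit is the compressible Euler system and dissipation disappears. In the second one dissipation survives, but the gas stays at a vanishing distance from one global Maxwellian and the limit is incompressible. We refer to~\cite{BGL,GSR} for weak solutions and to~\cite{BU} for small smooth ones. Gallagher and Tristani~\cite{GT} removed the smallness of the fluid data from the smooth theory by exploiting what is known on the limit system; see also~\cite{CGT}. Their flows are large in the incompressible scaling, but the Mach number and the variations of temperature still tend to zero.

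To see compressibility and dissipation together in a limit, one needs flows on which the Euler system gives no information. The basic example is the steady flow between two parallel plates, which contains both the heat conduction problem and the Couette problem~\cite{Sone}. Esposito, Lebowitz and Marra~\cite{ELM1,ELM2} derived the compressible Navier-Stokes-Fourier system in this setting by an expansion with boundary layers. Their work, which also allows a small body force, is the closest to ours. It requires the temperature gap and the relative velocity of the plates to be small. Its place in the problem of deriving Fourier's law is discussed in~\cite{BLR}.

Smallness of the wall data is also assumed in later work on general domains~\cite{EGKM1,EGKM2}, on the ghost effect~\cite{EGMW} and on Couette flow at fixed Knudsen number~\cite{DLY}. For large data, Arkeryd and Nouri~\cite{AN} constructed $L^1$ solutions in a slab by a compactness method, which gives neither uniqueness nor a hydrodynamic limit. To our knowledge, the limit for arbitrary wall data has remained open, even for plates at rest.

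We prove this limit here. For plates at rest we also show that it describes all the solutions having the symmetry of the problem, with no bound assumed as the Knudsen number goes to zero.

\subsection{The models}
We write $v=(v_1,v_\perp)\in\R\times\R^2$. The density $F(x,v)\ge0$ solves
\begin{equation}\label{B}
\eps\,v_1\partial_xF=Q(F,F)\quad\text{in }(0,1)\times\R^3,\qquad \int_0^1\!\!\int_{\R^3}F\,dv\,dx=1 .
\end{equation}
The hard-sphere operator is $Q(f,g):=Q^+(f,g)-\frac12(f\nu[g]+g\nu[f])$, where
$$
Q^+(f,g):=\int_{\R^3\times\Sp^2}|v-v_*|\,f'g'_*\,d\sigma\,dv_*,\qquad \nu[f]:=\int_{\R^3}|v-v_*|\,f_*\,dv_* .
$$
Here $d\sigma$ is the uniform probability measure, and $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
$$
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
$$
For $a=(p,u,\theta)\in(0,\infty)\times\R^2\times(0,\infty)$, let
$$
M_a(v):=\frac p\theta\,(2\pi\theta)^{-\frac32}\exp\Big(-\frac{v_1^2+|v_\perp-u|^2}{2\theta}\Big)
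$$
be the Maxwellian with pressure $p$, tangential velocity $u$ and temperature $\theta$. The plate $x=i$, $i\in\{0,1\}$, has velocity $U_i\in\R^2$ and temperature $\theta_i>0$. It reflects the gas diffusely:
\begin{equation}\label{BC}
F(0,v)=M_{p_0,U_0,\theta_0}(v)\ \text{ for }v_1>0,\qquad F(1,v)=M_{p_1,U_1,\theta_1}(v)\ \text{ for }v_1<0,
\end{equation}
where $p_i$ is determined by the condition $\int v_1F(i,v)\,dv=0$.

Given a Maxwellian $M$, we set $\cL_M\varphi:=-2M^{-1}Q(M,M\varphi)$. We denote by $\Pi_M$ the orthogonal projector of $L^2(M\,dv)$ onto $\operatorname{Ker}\cL_M=\operatorname{Span}(1,v,|v|^2)$. With $M=M_{1,0,1}$ and $B:=\frac12v_1(|v|^2-5)$, we define the positive numbers
$$
\mu_0:=\int v_1v_2\,\cL_M^{-1}(v_1v_2)\,M\,dv,\qquad \kappa_0:=\int B\,\cL_M^{-1}B\;M\,dv .
$$
For steady flows parallel to the plates, the compressible Navier-Stokes-Fourier system says that the pressure $\bar p$ is constant and that
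\begin{equation}\label{NSF}
\left\{
\begin{aligned}
&\partial_x\big(\mu_0\bar\theta^{\frac12}\partial_x\bar u\big)=0,\qquad
\partial_x\big(\kappa_0\bar\theta^{\frac12}\partial_x\bar\theta\big)+\mu_0\bar\theta^{\frac12}|\partial_x\bar u|^2=0,\\
&(\bar u,\bar\theta)(i)=(U_i,\theta_i),\qquad \bar p\int_0^1\bar\theta^{-1}\,dx=1 .
\end{aligned}\right.
\end{equation}
It has a unique solution $\bar a=(\bar p,\bar u,\bar\theta)$ for all wall data, see Appendix~\ref{appB}.

\subsection{Notation}
We set $\vv:=1+|v|$. For $k\in\R$, the space $L^{\infty,k}_v$ has the norm $\|f\|_k:=\|\vv^kf\|_{L^\infty}$. Integrals with no specified variable are taken over $v\in\R^3$. By a \emph{solution} we mean a nonnegative distributional solution $F\in C([0,1],L^1_v)$ such that $\sup_x\|F(x)\|_k$ is finite for every $k$. For $F=F(v)\ge0$ we write
$$
\rho:=\int F,\qquad n:=\int|v_1|F,\qquad m_k:=\int|v|^kF,\qquad H:=\int v_1F\log F .
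$$
With $d\Xi:=|v-v_*|\,d\sigma\,dv_*\,dv$, $X:=(F'F'_*)^{\frac12}$ and $Y:=(FF_*)^{\frac12}$, the entropy production is
$$
D:=\frac12\int(X^2-Y^2)\log\frac XY\,d\Xi\ \ge\ \int(X-Y)^2\,d\Xi .
$$
For $K\ge1$, we say that $F(x,v)$ belongs to $\cU_K$ if, for every $x$,
\begin{equation}\label{UK}
\int\vv^2F\le K,\qquad \int_{v_1>0}v_1F\ge\frac1K,\qquad \int_{v_1<0}|v_1|F\ge\frac1K\,\cdotp
\end{equation}
These conditions bound the density and the energy, and they exclude vacuum and zero temperature. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $\eps$ and of the solution, and $A\approx B$ if $A\lesssim B\lesssim A$.

\subsection{Main results}
\begin{thm}\label{thm1}
Let $U_0,U_1\in\R^2$ and $\theta_0,\theta_1>0$ be arbitrary. For every sufficiently large $K$ there is $\eps_0>0$ such that, for $\eps\le\eps_0$, problem \eqref{B}--\eqref{BC} has exactly one solution $F^\eps$ in $\cU_K$. It is positive, and for every $k$
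\begin{equation}\label{conv}
\sup_{0\le x\le1}\big\|F^\eps(x)-M_{\bar a(x)}\big\|_k\le C_k\,\eps .
\end{equation}
Moreover its shear stress and its energy flux satisfy
\begin{equation}\label{laws}
\begin{aligned}
\frac1\eps\int v_1v_\perp F^\eps&=-\mu_0\bar\theta^{\frac12}\partial_x\bar u+O(\eps),\\
\frac1\eps\int v_1\frac{|v|^2}2F^\eps&=-\kappa_0\bar\theta^{\frac12}\partial_x\bar\theta-\mu_0\bar\theta^{\frac12}\,\bar u\cdot\partial_x\bar u+O(\eps).
\end{aligned}
\end{equation}
\end{thm}

\begin{thm}\label{thm2}
Let $U_0=U_1=0$ and let $\theta_0,\theta_1>0$ be arbitrary. There is $\eps_0>0$ such that, for $\eps\le\eps_0$, problem \eqref{B}--\eqref{BC} has exactly one solution which is invariant under $v_\perp\mapsto-v_\perp$. It satisfies \eqref{conv} with $\bar u=0$ and $\bar\theta^{\frac32}=(1-x)\theta_0^{\frac32}+x\theta_1^{\frac32}$, as well as Fourier's law
$$
\frac1\eps\int v_1\frac{|v|^2}2F^\eps=\frac{2\kappa_0}3\Big(\theta_0^{\frac32}-\theta_1^{\frac32}\Big)+O(\eps).
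$$
\end{thm}

\begin{Rmk}
The Knudsen number is the only small parameter. In particular the Couette flow may be supersonic, with arbitrarily strong viscous heating. Estimate \eqref{conv} holds up to the walls.
\end{Rmk}

\begin{Rmk}
For moving plates, or without the symmetry, we do not exclude other families of solutions leaving every $\cU_K$ as $\eps\to0$. We do not treat body forces or stability in time. The proofs use the planar geometry and the hard-sphere kernel.
\end{Rmk}

The proof involves no expansion and no boundary layer corrector. At each point we compare $F$ with a Maxwellian defined by moments of $F$ which are fluxes. The relative entropy flux, corrected for large velocities, then satisfies a differential inequality which can be integrated starting from either wall. This shows that every solution in $\cU_K$ obeys \eqref{conv}. Such a solution lies strictly inside $\cU_K$, so existence follows by a degree argument. Indefinite Lyapunov functionals of this kind are classical near a constant Maxwellian, see~\cite{BCN} and the observation of Nazarov reported in~\cite{PZ}. We measure the distance to equilibrium through $\sqrt F$, following~\cite{GSR}. This avoids Gaussian weights, which are troublesome when the temperature varies by a large factor.

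Theorem~\ref{thm2} requires in addition a substitute for the maximum principle on the temperature. Its main ingredient is the scale invariant inequality $|H|\lesssim m_1+D/\rho$, which we deduce from the Strichartz estimate.

\section{Main steps of the proof of Theorems~\ref{thm1} and~\ref{thm2}}
\subsection{Main reductions}
We set $z:=x/\eps$ and $L:=1/\eps$, so that
\begin{equation}\label{Bz}
v_1\partial_zF=Q(F,F)\quad\text{on }[0,L].
\end{equation}
By the conservation laws $\int v_1F=0$ everywhere, and the quantities
$$
p:=\int v_1^2F,\qquad J=(\tau,q):=\int\Phi F,\quad\text{where }\ \Phi:=\Big(v_1v_\perp,\ v_1\frac{|v|^2}2\Big),
$$
do not depend on $z$. Let $\Gamma(u,\theta):=(q-\tau\cdot u)/\theta$. For every Maxwellian $M=M_{p',u,\theta}$,
\begin{equation}\label{rel}
H(F|M):=\int v_1\Big(F\log\frac FM-F+M\Big)=H+\Gamma(u,\theta).
\end{equation}
The next lemma is the $H$-theorem, with the boundary inequality of~\cite{DG}.

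\begin{lem}\label{lemH}
A nonzero solution of \eqref{Bz} with diffuse reflection is positive and satisfies $\partial_zH=-D$. If $M^0$ is the Maxwellian emitted at $z=0$, then
\begin{equation}\label{DG}
H(0)+\Gamma(U_0,\theta_0)\le-\int|v_1|\big(\sqrt{F(0)}-\sqrt{M^0}\big)^2 .
\end{equation}
The same holds at $z=L$ for $-H(L)-\Gamma(U_1,\theta_1)$. In particular
\begin{equation}\label{totalD}
\int_0^LD\,dz\le\Gamma(U_1,\theta_1)-\Gamma(U_0,\theta_0),
\end{equation}
and if the right-hand side vanishes then $F$ coincides with both emitted Maxwellians.
\end{lem}
\begin{proof}
Since $p>0$, both emitted Maxwellians are nonzero, and Duhamel's formula gives $F>0$. We integrate $v_1\partial_z(F\log F-F)=Q(F,F)\log F$ in $z$, for fixed $v$. The boundary terms, $\nu F\log F$ and $Q^+\log^+F$ are integrable, hence so is $Q^+\log F$. The usual symmetrization is therefore valid and gives $\partial_zH=-D$. At $z=0$ the integrand of $H(F|M^0)$ vanishes for $v_1>0$, and $F\log(F/M)-F+M\ge(\sqrt F-\sqrt M)^2$. This proves \eqref{DG}, and the rest follows.
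\end{proof}

We shall often use the following fact. If $f\ge0$ and $\partial_zZ\le f-c|Z|$ on $[0,L]$, then
\begin{equation}\label{ode}
|Z(z)|\le e^{-cz}Z(0)_++e^{-c(L-z)}Z(L)_-+\int_0^Le^{-c|z-z'|}f(z')\,dz' .
\end{equation}
To see this, integrate $\partial_zZ\le f-cZ$ from $0$, and $\partial_zZ\le f+cZ$ from $L$.

The theorems follow from four propositions, which are proved in Sections~\ref{sec4} and~\ref{sec5}. In the first three, the constants depend on $K$ and are uniform for wall data in a compact set.

\begin{prop}\label{Pbound}
If $F\in\cU_K$, then $\nu[F]\ge\nu_0\vv$ with $\nu_0=\nu_0(K)>0$. Assume also that all the norms $\sup_z\|F(z)\|_k$ are finite, that $v_1\partial_zF+\nu[F]F=S$ on $[0,L]$ with $0\le S\le Q^+(F,F)$, and that the incoming data are multiples of the wall Maxwellians. Then
$$
\sup_z\big(\|F\|_k+\|Q^+(F,F)\|_k\big)\le A_k\quad\text{for all }k,
$$
where $A_k$ is independent of $F$ and of $L>0$.
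\end{prop}

\begin{prop}\label{Pconv}
For $\eps\le1$, every solution of \eqref{B}--\eqref{BC} in $\cU_K$ satisfies \eqref{conv} and \eqref{laws}.
\end{prop}

\begin{prop}\label{Puniq}
For $\eps$ small enough, \eqref{B}--\eqref{BC} has at most one solution in $\cU_K$.
\end{prop}

\begin{prop}\label{Papriori}
Let $U_0=U_1=0$. There are $K$ and $\eps_0>0$, depending only on $\theta_0$ and $\theta_1$, such that for $\eps\le\eps_0$ every solution of \eqref{B}--\eqref{BC} which is even in $v_\perp$ belongs to $\cU_K$.
\end{prop}

\subsection{End of the proof of Theorems~\ref{thm1} and~\ref{thm2}}
For Theorem~\ref{thm1} it remains to construct one solution satisfying \eqref{conv}. We use the fixed point index of compact maps on a relatively open subset of a closed convex set~\cite{Amann}. It is invariant under compact homotopies with no fixed point on the boundary, it equals one for a constant map into the open set, and it vanishes if there is no fixed point.

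Let $t\in[0,2]$. We give the right wall the data $(U_0,\theta_0)$ for $t\le1$, and we move them linearly to $(U_1,\theta_1)$ as $t$ goes from $1$ to $2$. Let $N_0$ and $N_1^t$ be the wall Maxwellians, normalized to emit a unit mass flux. We choose $K$ so that the fluid Maxwellians $M_{\bar a}$ of all these data, multiplied by a constant so as to equal $N_0$ at $x=0$, belong to $\cU_{K/2}$. With the constants of Proposition~\ref{Pbound}, we set
$$
E(v):=\inf_{k\in\mathbb N}A_k\vv^{-k},\qquad E_1:=\nu_0^{-1}E+N_0+K\sup_tN_1^t .
$$
Let $\mathcal B:=\{F\in C([0,1],L^1_v):0\le F\le E_1\}$, and let $\mathcal O$ be the relatively open subset where the inequalities \eqref{UK} are strict. For $F\in\overline{\mathcal O}$ we define $G=\mathcal T_t(F)$ by
$$
v_1\partial_xG=\beta\Big(\min\big(Q^+(F,F),E\big)-\nu[F]G\Big),\qquad \beta:=\frac{\min(t,1)}{\eps\iint F\,dv\,dx},
$$
with incoming data $N_0$ at $x=0$ and $\big(\int_{v_1>0}v_1F(1)\big)N_1^t$ at $x=1$.

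Duhamel's formula shows that $G\in\mathcal B$ and that $G$ depends continuously on $(t,F)$. The homotopy is compact. Indeed $\beta$ is bounded, $\nu[F]$ is uniformly Lipschitz in $v$, and by \eqref{BD} below the source term stays in a compact subset of $L^1_v$. Hence on $\{|v_1|\ge\delta,\ |v|\le1/\delta\}$ the functions $G$ are uniformly Lipschitz in $x$ and $L^1$-equicontinuous in $v$. The other velocities contribute little, since $G\le E_1$.

Let $F$ be a fixed point with $t>0$. Proposition~\ref{Pbound}, in the variable $z=\beta x$, gives $Q^+(F,F)\le E$, so $v_1\partial_xF=\beta Q(F,F)$. The mass flux is constant and vanishes at $x=1$, so diffuse reflection holds at both walls. If $t\le1$, Lemma~\ref{lemH} gives $F=N_0$. If $t>1$, then $F/\iint F$ solves \eqref{B}--\eqref{BC} and lies in $\cU_{K'}$, with $K'$ depending only on $K$. By Proposition~\ref{Pconv}, $F$ is within $O(\eps)$ of the normalized fluid Maxwellian. In both cases $F\in\mathcal O$ if $\eps$ is small.

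For $t=0$ we interpolate linearly between the factor $\int_{v_1>0}v_1F(1)$ and $1$. The only fixed point remains $N_0$, and we end at a constant map. Thus $\mathcal T_2$ has index one, and Theorem~\ref{thm1} is proved.

If $U_0=U_1=0$, the solution of Theorem~\ref{thm1} is even in $v_\perp$ by uniqueness. By Proposition~\ref{Papriori} there is no other even solution. This proves Theorem~\ref{thm2}. \qed

\section{Estimates on the collision operator}
\subsection{Estimates on the gain term}
We fix $v$ and $v_*$ and view $\sigma$ as a random variable. For every unit vector $e$,
\begin{equation}\label{arch}
v'\cdot e\ \text{ is uniformly distributed on an interval of length }|v-v_*| .
\end{equation}
Similarly $|v'|^2$ is uniformly distributed on a subinterval of $[0,|v|^2+|v_*|^2]$ with the same midpoint. By convexity, as in~\cite{Bobylev},
\begin{equation}\label{pov0}
\int|v'|^kd\sigma\le\frac2{k+2}\big(|v|^2+|v_*|^2\big)^{\frac k2}\quad(k\ge2),
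\end{equation}
and the reverse inequality holds for $k=1$. We insert this in the weak form of $Q$ and distinguish whether or not one of the two speeds is much smaller than the other. We obtain
\begin{align}
\int|v|^kQ(F,F)&\le-c\,\rho\,m_{k+1}+C_k\,m_1m_k\qquad(k\ge4),\label{pov}\\
\int|v|\,Q(F,F)&\ge c\,\rho\,m_2-C\,m_1^2 .\label{pov1}
\end{align}

Let $[f]$ be the supremum over unit vectors $e$ of the $L^\infty$ norm of $s\mapsto\int_{v\cdot e=s}|f|$.
\begin{lem}
For $k>4$ there holds
\begin{gather}
[Q^+(f,g)]\le\|f\|_{L^1}\|g\|_{L^1},\qquad \|Q^+(f,g)\|_{L^\infty}\lesssim[f]\,[g],\label{carl1}\\
\|Q^+(f,g)\|_{L^\infty}\lesssim\|\vv^3f\|_{L^4}\|\vv^3g\|_{L^4},\label{carl2}\\
\|Q^+(f,g)\|_{k-1}+\|Q(f,g)\|_{k-1}\lesssim\|f\|_k\|g\|_k .\label{carl3}
\end{gather}
\end{lem}
\begin{proof}
The first bound is \eqref{arch}. For the others we may mollify $f$ and $g$, and use the representation of Carleman~\cite{Carleman}:
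\begin{equation}\label{carl}
Q^+(f,g)(v)=c\iint\delta(y\cdot w)f(v+y)g(v+w)\,dy\,dw=c\int\frac{f(v+y)}{|y|}\int_{v+y^\perp}g\ dy .
\end{equation}
The integral $\int|y|^{-1}|f(v+y)|\,dy$ is a multiple of the average of the integrals of $|f|$ over the planes through $v$. This gives \eqref{carl1}. Since $[\vv^{-3}]<\infty$, the Cauchy-Schwarz inequality bounds $|Q^+(f,g)(v)|^2$ by a constant times the product of $\int\langle w\rangle^3f(w)^2|w-v|^{-1}dw$ and the same integral for $g$. A second application gives \eqref{carl2}. Finally one of $|v'|,|v'_*|$ is at least $|v|/\sqrt2$. Taking the plane integral in that variable gives a factor $\vv^{2-k}$, and the other integral gives $\vv^{-1}$. This proves \eqref{carl3}.
\end{proof}
Weights can be inserted in these bounds, because $\vv\le\langle v'\rangle\langle v'_*\rangle$. We also use the smoothing estimate of Lions~\cite{Lions}, in the form given by Bouchut and Desvillettes~\cite{BD}:
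\begin{equation}\label{BD}
\|Q^+(f,f)\|_{\dot H^1}\lesssim\|\vv^3f\|_{L^2}^2 .
\end{equation}

\subsection{Estimates on the entropy production}
The next lemma relies on Strichartz estimates, which have been applied to the Cauchy problem for the Boltzmann equation in~\cite{CDP}.

\begin{lem}\label{lemlog}
Let $F\ge0$ with $\rho,m_1\in(0,\infty)$, and set $b:=2m_1/\rho$. With universal constants,
\begin{gather}
\int_{F>\lambda}\nu[F]\,F\log\frac F\lambda\lesssim D+\lambda^{-\frac13}\rho^{\frac32}\Big(\int_{F>\lambda}F\Big)^{\frac56}\quad\text{for all }\lambda>0,\label{log1}\\
\int|v|\,F\log\langle v/b\rangle\lesssim m_1+D/\rho .\label{log2}
\end{gather}
If moreover $\int v_1F=0$, then
\begin{equation}\label{log3}
|H|\lesssim m_1+D/\rho .
\end{equation}
\end{lem}
\begin{proof}
For $w\ge1$ there holds
\begin{equation}\label{elem}
Y^2\log w\lesssim(X^2-Y^2)\log(X/Y)+wXY .
\end{equation}
Indeed the last term dominates if $X\ge Y/(2\sqrt w)$, and the first one does otherwise.

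Let $\mathcal Ef(t,\xi):=\int e^{i(\xi\cdot v+t|v|^2)}f(v)\,dv$. Up to a constant, $d\Xi$ is the measure
$$
\delta(v+v_*-v'-v'_*)\,\delta(|v|^2+|v_*|^2-|v'|^2-|v'_*|^2)\,dv\,dv_*\,dv'\,dv'_* .
$$
Hence
$$
\int f_1(v)f_2(v_*)f_3(v')f_4(v'_*)\,d\Xi=c\int_{\R\times\R^3}\mathcal Ef_1\,\mathcal Ef_2\,\overline{\mathcal Ef_3\,\mathcal Ef_4}\ dt\,d\xi .
$$
The Strichartz inequality~\cite{Strichartz} states that $\|\mathcal Ef\|_{L^{10/3}}\lesssim\|f\|_{L^2}$. Interpolation with $\|\mathcal Ef\|_{L^\infty}\le\|f\|_{L^1}$ gives $\|\mathcal Ef\|_{L^{10}}\lesssim\|f\|_{L^{6/5}}$. So the form above is bounded by the $L^{6/5}$ norm of any one factor times the $L^2$ norms of the other three.

Integrating \eqref{elem} over $\{F(v)>\lambda\}$ with $w=(F/\lambda)^{1/3}$ now gives \eqref{log1}. Next we integrate it over $\{|v_*|\le b\}$ with $w=\langle v/b\rangle^{1/2}$. This set carries a mass at least $\rho/2$, and
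$$
\|\un_{|v|\le b}\sqrt F\|_{L^{6/5}}\lesssim b\sqrt\rho,\qquad\|\langle v/b\rangle^{\frac12}\sqrt F\|_{L^2}\lesssim\sqrt\rho .
$$
Therefore $\rho\int_{|v|\ge2b}|v|F\log\langle v/b\rangle\lesssim D+b\rho^2$, which gives \eqref{log2}.

If $\int v_1F=0$, then $H=\int v_1F\log(F/\lambda)$ with $\lambda:=\rho b^{-3}$, and $\nu[F]\ge\rho|v_1|$ by Jensen's inequality. The region $F>\lambda$ is controlled by \eqref{log1}. On the other region we use \eqref{log2} and
$$
F\log^+(\lambda/F)\le5F\log\langle v/b\rangle+\lambda\langle v/b\rangle^{-5}.\qedhere
$$
\end{proof}

To a function $F\ge0$ with $\int v_1F=0$ we associate $M[F]:=M_a$, where $a=(p,u,\theta)$ is given by
\begin{equation}\label{defa}
p=\int v_1^2F,\qquad pu=\int v_1^2v_\perp F,\qquad 3p\theta=\int v_1^4F .
\end{equation}
Thus $F-M[F]$ is orthogonal to
\begin{equation}\label{five}
v_1,\quad v_1^2,\quad v_1^2v_2,\quad v_1^2v_3,\quad v_1^4 .
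\end{equation}
Differentiating these five moments with respect to the five parameters of a general Maxwellian, at zero normal velocity, we see that they are linearly independent on $M_a\operatorname{Ker}\cL_{M_a}$.

\begin{lem}\label{lemcoer}
Let $F\ge0$ satisfy $\int v_1F=0$, $n\ge1/K$ and $\int\vv^{12}F\le K$. Then the parameters of $M:=M[F]$ lie in a compact set depending on $K$, and $g:=\sqrt F-\sqrt M$ satisfies
$$
\int\vv g^2\le C_K\,D,\qquad |H(F|M)|\le C_K\big(D^{\frac23}+D\big).
$$
\end{lem}
\begin{proof}
The first assertion follows from $p\ge n^2/\rho$ and $\int v_1^4F\ge p^2/\rho$. Note also that $\nu[F]\ge n/2$, as one sees by keeping the $v_*$ such that $v_1v_{*1}<0$. Since $\nu[F]\ge\rho|v|-m_1$, we get $\nu[F]\gtrsim\vv$.

If the first inequality fails, there is a sequence $F_j$ with $g_j\neq0$ and $D(F_j)=o(\int\vv g_j^2)$. In particular $D(F_j)\to0$. We first argue as in~\cite{Lions}. By \eqref{log1} the sequence is equi-integrable, so a weak $L^2$ limit $f$ of $\sqrt{F_j}$ is nonzero. The Cauchy-Schwarz inequality on bounded sets and the moment bound give $\int|X_j-Y_j|\,d\Xi\to0$. Hence
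$$
Q^+\big(\sqrt{F_j},\sqrt{F_j}\big)-\sqrt{F_j}\,\nu\big[\sqrt{F_j}\big]\to0\quad\text{in }L^1 .
$$
The first term is precompact in $L^1_{\rm loc}$ by \eqref{BD}, and $\nu[\sqrt{F_j}]\to\nu[f]>0$ locally uniformly. So along a subsequence $F_j\to f^2$ almost everywhere and in $L^1(\vv^8dv)$. By Fatou's lemma $D(f^2)=0$, so $f^2$ is a Maxwellian~\cite{CIP}. Then $M[F_j]\to f^2$ and $\|\vv^4g_j\|_{L^2}\to0$.

We drop the index and set $\varphi:=g/\sqrt M$. There holds
$$
X-Y=\sqrt{MM_*}\,(\varphi'+\varphi'_*-\varphi-\varphi_*)+(g'g'_*-gg_*).
$$
By the spectral gap \eqref{gap}, the function $g^\perp:=g-\sqrt M\,\Pi_M\varphi$ satisfies
$$
\int\vv(g^\perp)^2\lesssim D+\Big(\int\vv g^2\Big)^2=o\Big(\int\vv g^2\Big).
$$
For $\psi$ in the list \eqref{five}, we have $2\int\psi\sqrt Mg=-\int\psi g^2=o(\|g\|_{L^2})$. So $g-g^\perp$ is also negligible compared with $g$, which is absurd.

For the second inequality let $\lambda:=4\sup M$, so that $F\le4g^2$ on $\{F>\lambda\}$. We have
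\begin{equation}\label{hg}
0\le F\log\frac FM-F+M\lesssim g^2\Big(1+\log^+\frac FM\Big)\lesssim\vv^2g^2+F\log^+\frac F\lambda\,\cdotp
\end{equation}
By interpolation $\int\vv^3g^2\lesssim D^{2/3}$. By \eqref{log1} the last term contributes $O(D+D^{5/6})$.
\end{proof}

\section{Proof of Propositions~\ref{Pbound}, \ref{Pconv} and~\ref{Puniq}}\label{sec4}
\subsection{Proof of Proposition~\ref{Pbound}}
We have $\rho\ge n^2/K\gtrsim1$, and the lower bound on $\nu[F]$ is obtained as in Lemma~\ref{lemcoer}. The incoming Maxwellians have bounded amplitudes by \eqref{UK}.

\smallskip\noindent{\it Step 1: moments.}
Let $k\ge4$, $Z^\pm:=\int_{\pm v_1>0}|v_1||v|^kF$ and $Z:=Z^+-Z^-$. By \eqref{pov} and interpolation,
$$
\partial_zZ\le C-c\,m_{k+1}\le C-c|Z|,\qquad Z(0)\le C,\qquad Z(L)\ge-C .
$$
By \eqref{ode}, $Z$ is bounded, so $\int_Im_{k+1}\,dz\lesssim1$ on every interval $I$ of length at most one. Now $Z^\pm\le m_{k+1}$ and $\pm\partial_zZ^\pm\le\int|v|^kQ^+(F,F)\lesssim m_{k+1}$. We integrate from the wall if it is within distance one, and otherwise we average over the starting point. This gives $Z^\pm\lesssim1$.

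By \eqref{carl1}, $\int Q^+(F,F)\,dv_\perp\le K^2$. Since $\nu\ge\nu_0$, Duhamel's formula gives $\int F\,dv_\perp\lesssim1$. All the moments of $F$ are then bounded, thanks to H\"older's inequality
\begin{equation}\label{hold}
\int\vv^j|f|\le\Big(\int|v_1|\vv^{3j}|f|\Big)^{\frac13}\Big(\int|v_1|^{-\frac12}|f|\Big)^{\frac23}.
\end{equation}

\smallskip\noindent{\it Step 2: pointwise bounds.}
Let $G:=\vv^kF$, $A:=\|G\|_{L^\infty_{z,v}}$ and $G_\delta:=G\un_{|v_1|\ge\delta}$, with $\delta\le1$. For $|v_1|\ge\delta$, the Duhamel kernel at distance $s$ is at most
$$
|v_1|^{-1}e^{-\nu_0s(1+|v_1|)/|v_1|}\le e^{-\nu_0s}\min\big(\delta^{-1},(\nu_0s)^{-1}\big).
$$
So \eqref{carl1} gives $[G_\delta]\lesssim\log(2/\delta)$. Step 1 and the Cauchy-Schwarz inequality give $\int\vv^{12}(G-G_\delta)\lesssim\delta^{1/2}$. By \eqref{carl1} and \eqref{carl2},
$$
Q^+(G,G)\le Q^+(G_\delta,G_\delta)+2Q^+(G-G_\delta,G)\lesssim\log^2(2/\delta)+A^{\frac32}\delta^{\frac18}.
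$$
We take $\delta=(1+A)^{-12}$. Duhamel's formula yields $A\lesssim\log^2(2+A)$, so $A\lesssim1$. The bound on $Q^+$ follows from \eqref{carl3}. \qed

\subsection{Proof of Proposition~\ref{Pconv}}
We write $M=M_{a(z)}:=M[F(z)]$ and $r:=F-M$. Recall that $p$ is constant.

\begin{lem}\label{lemloc}
For every $k$,
$$
|J|+\sup_z\big(\|r\|_k+|\partial_za|\big)+|a(0)-(p_0,U_0,\theta_0)|+|a(L)-(p_1,U_1,\theta_1)|\lesssim\eps .
$$
\end{lem}
\begin{proof}
By Proposition~\ref{Pbound}, Lemma~\ref{lemcoer} applies at each $z$. With $g=\sqrt F-\sqrt M$, we also have $\int\vv^j|r|\lesssim\|g\|_{L^2}$ for every $j$. The moments \eqref{defa} are fluxes, so
\begin{equation}\label{aprime}
p\,\partial_zu=\int v_1v_\perp Q(F,F),\qquad 3p\,\partial_z\theta=\int v_1^3\,Q(F,F).
\end{equation}
Since $Q(F,F)=Q(r,F+M)$ and $J=\int\Phi\,r$, we obtain
\begin{equation}\label{small}
|\partial_za|+|J|\lesssim\int\vv^4|r|\lesssim\|g\|_{L^2}\lesssim\sqrt D .
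\end{equation}
With \eqref{totalD} this gives $L|J|^2\lesssim|J|$, that is $|J|\lesssim\eps$.

\smallskip\noindent{\it Step 1: a Lyapunov functional.}
By \eqref{rel} and \eqref{small},
\begin{equation}\label{L1}
\partial_zH(F|M)=-D+\partial_z\Gamma(u,\theta)\le-c\|g\|_{L^2}^2+C\eps^2 .
\end{equation}
We need a similar inequality for large velocities. We write $X^2-Y^2=2Y(X-Y)+(X-Y)^2$ and use $g/\sqrt F\le1$ to get
$$
(X^2-Y^2)\frac g{\sqrt F}\le\big(X-Y+g\sqrt{F_*}\big)^2-g^2F_* .
$$
Moreover $X-Y+g\sqrt{F_*}=g'\sqrt{F'_*}+\sqrt{M'}g'_*-\sqrt Mg_*$. Hence
$$
v_1\partial_z(g^2)+\nu[F]g^2\le3Q^+(g^2,F+M)+3M\nu[g^2]-2v_1g\,\partial_z\sqrt M .
$$
By \eqref{pov0},
$$
\int|v|^kQ^+(g^2,F+M)\le\frac Ck\int|v|^{k+1}g^2+C_k\int\vv^kg^2
$$
with $C$ independent of $k$. We fix $k$ large and set $N:=\int\vv^{k+1}g^2$. Using \eqref{small} and interpolation, we find $\partial_z\int v_1|v|^kg^2\le-cN+C\|g\|_{L^2}^2$. So for $\Lambda$ large enough, the functional
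$$
Z:=\Lambda H(F|M)+\int v_1|v|^kg^2
$$
satisfies, by \eqref{L1}, the first bound of \eqref{hg} and the boundedness of $F$,
\begin{equation}\label{L2}
\partial_zZ\le-cN+C\eps^2,\qquad|Z|\lesssim N .
\end{equation}

\smallskip\noindent{\it Step 2: the walls.}
Let $b_0$ be the integral in \eqref{DG}, and $b_1$ its analogue at $z=L$. Each weight in \eqref{defa} contains a factor $v_1$, and $M[M^0]=M^0$. The Cauchy-Schwarz inequality therefore gives
$$
|a(0)-(p_0,U_0,\theta_0)|\lesssim\sqrt{b_0}.
$$
By \eqref{rel} and \eqref{DG}, $H(F|M)\le-b_0+C\eps\sqrt{b_0}$ at $z=0$. For $v_1>0$ we have $g(0)=\sqrt{M^0}-\sqrt M$, so $\int v_1|v|^kg(0)^2\le Cb_0$. Increasing $\Lambda$, we obtain
$$
Z(0)\le-b_0+C\eps^2,\qquad\text{and likewise}\qquad Z(L)\ge b_1-C\eps^2 .
$$
By \eqref{L2} and \eqref{ode}, $|Z|\lesssim\eps^2$ everywhere. It follows that $b_0+b_1\lesssim\eps^2$, and that $\int_IN\,dz\lesssim\eps^2$ on every unit interval $I$.

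\smallskip\noindent{\it Step 3: pointwise bounds.}
We now know that $\int_I\int\vv^j|r|\,dv\,dz\lesssim\eps$, and that the incoming data of $r$ are $O(\eps)$ with Gaussian decay. The function $r$ solves
\begin{equation}\label{eqr}
v_1\partial_zr+\nu[F]r=Q^+(r,F+M)-M\nu[r]-v_1\partial_zM .
\end{equation}
So $|\partial_z\int|v_1|\vv^j|r||\lesssim\int\vv^{j+4}|r|$, and therefore $\sup_z\int|v_1|\vv^j|r|\lesssim\eps$ for all $j$. Let $A:=\sup_z\|r\|_k$, with $k\ge4$ arbitrary. By \eqref{hold}, $\int\vv^j|r|\lesssim\eps^{1/3}A^{2/3}$, whence
$$
\|\vv^{k+3}r\|_{L^4}\le A^{\frac34}\Big(\int\vv^{k+12}|r|\Big)^{\frac14}\lesssim\eps^{\frac1{12}}A^{\frac{11}{12}}.
$$
Duhamel's formula for \eqref{eqr}, with \eqref{carl2} and \eqref{small}, gives $A\lesssim\eps+\eps^{1/3}A^{2/3}+\eps^{1/12}A^{11/12}$. Thus $A\lesssim\eps$, and \eqref{small} bounds $\partial_za$.
\end{proof}

We can now derive the fluid equations. Let $\Psi_a$ be the solution of $\cL_M\Psi_a=\Phi-\Pi_M\Phi$ which is orthogonal to $\operatorname{Ker}\cL_M$. By Lemma~\ref{leminv} it grows polynomially in $v$ and is smooth in $a$. By parity $\Pi_M\Phi$ is a multiple of $v_1$, so the weak form of $Q$ gives
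$$
\int\Psi_a\,Q(F,F)=-\int r\,\cL_M\Psi_a+\int\Psi_a\,Q(r,r)=-J+\int\Psi_a\,Q(r,r).
$$
Let $\xi:=(v_1,v_\perp-u)/\sqrt\theta$, and let $\hat A,\hat B$ be the images of $v_1v_\perp$ and $B$ under $\cL^{-1}_{M_{1,0,1}}$. By scaling,
$$
\Psi_a=\frac{\theta^{\frac32}}p\Big(\hat A(\xi),\ \sqrt\theta\,\hat B(\xi)+u\cdot\hat A(\xi)\Big),\qquad
\frac{\partial_zM}M=\frac{\xi_\perp\cdot\partial_zu}{\sqrt\theta}+\frac{|\xi|^2-5}{2\theta}\,\partial_z\theta .
$$
The cross terms vanish by parity in $\xi_\perp$, and we find
$$
\int v_1\Psi_a\,\partial_zM=\sqrt\theta\,\partial_zW,\qquad W:=\Big(\mu_0u,\ \kappa_0\theta+\frac{\mu_0}2|u|^2\Big).
$$
Testing \eqref{Bz} against $\theta^{-1/2}\Psi_a$ thus gives the exact identity
\begin{equation}\label{CE}
\begin{gathered}
\partial_z\Big(W+\theta^{-\frac12}\int v_1\Psi_a\,r\Big)=-\theta^{-\frac12}J+\mathcal R,\\
\mathcal R:=\int v_1\,\partial_za\cdot\nabla_a\big(\theta^{-\frac12}\Psi_a\big)\,r+\theta^{-\frac12}\int\Psi_a\,Q(r,r).
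\end{gathered}
\end{equation}
By Lemma~\ref{lemloc}, $\mathcal R=O(\eps^2)$. We integrate in $z$ and return to the variable $x$. With the notation of Appendix~\ref{appB}, we obtain $\mathcal G(W,J/\eps)=(W_0,W_1)+O(\eps)$. By Lemma~\ref{lemNS}, $(u,\theta)=(\bar u,\bar\theta)+O(\eps)$ and \eqref{laws} holds. Finally the mass constraint reads
\begin{equation}\label{mass}
p\int_0^1\theta^{-1}\,dx+\iint r\,dv\,dx=1,
\end{equation}
so $p=\bar p+O(\eps)$. This proves \eqref{conv}. \qed

\subsection{Proof of Proposition~\ref{Puniq}}
Let $F$ and $\tilde F$ be two solutions in $\cU_K$. We denote by $\delta$ the difference of the corresponding quantities. We fix $k$ large, and set $A:=\sup_z|\delta a|$ and $R:=\sup_z\|\delta r\|_k$. The main point is that, for small $\eps$,
\begin{equation}\label{claim}
R\lesssim|\delta J|+\eps A .
\end{equation}

\smallskip\noindent{\it Step 1: the equation for $\delta r$.}
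Let $\mathcal N:=\operatorname{Span}(1,v_\perp,|v|^2)$. We subtract the equations $v_1\partial_zr=2Q(M,r)+Q(r,r)-v_1\partial_zM$. By Lemma~\ref{lemloc}, \eqref{carl3} and \eqref{aprime},
\begin{equation}\label{eqdr}
v_1\partial_z\delta r=2Q(M,\delta r)-v_1M\varphi+S,\qquad\|S\|_{k-1}\lesssim\eps(A+R).
\end{equation}
Here $\varphi(z)\in\mathcal N$ is a linear function, with bounded coefficients, of $\int(v_1v_\perp,v_1^3)\,Q(M,\delta r)$.

At $z=0$ and for $v_1>0$ we have $r=M_{a+e}-M_a$, where $e:=(p_0,U_0,\theta_0)-a(0)=O(\eps)$. Hence $\delta r=\delta e\cdot\nabla_aM+O(\eps(A+|\delta e|))$ there. The derivatives of $M_a$ are linearly independent on $\{v_1>0\}$, so
\begin{equation}\label{dwall}
|\delta e|\lesssim R+\eps A .
\end{equation}
In particular the incoming datum of $\delta r$ belongs to $M\mathcal N$, up to $O(\eps(A+R))$. The same holds at $z=L$.

\smallskip\noindent{\it Step 2: compactness.}
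If \eqref{claim} fails, there is a sequence $\eps\to0$ along which $R>0$ and $|\delta J|+\eps A=o(R)$. Let $h_\eps:=\delta r/R$, translated in $z$ so that $\|h_\eps(0)\|_k\ge3/4$. Up to extraction, the intervals converge to a line or a half-line, and $M$ converges locally uniformly to a Maxwellian independent of $z$. Since $v_1\partial_zh_\eps$ is bounded in $L^{\infty,k-1}_v$, we may assume that $h_\eps(z)\to h(z)$ weakly-$*$, locally uniformly in $z$.

The limit is not zero. Indeed, write $2Q(M,\cdot)=\cK_M-\nu[M]$. By Lemma~\ref{lemK} and Duhamel's formula, there is $V$ such that $\vv^k|h_\eps|\le\frac12+o(1)$ for $|v|\ge V$. If $h=0$, then $\cK_Mh_\eps$ and $\varphi/R$ tend to zero locally uniformly, by the same lemma, and so does the incoming datum at a wall which remains at bounded distance. Duhamel's formula then gives $h_\eps(0)\to0$ uniformly for $|v|\le V$. This contradicts $\|h_\eps(0)\|_k\ge3/4$.

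\smallskip\noindent{\it Step 3: the limit vanishes.}
The function $h$ solves \eqref{eqdr} with $S=0$ and a bounded $\varphi$. It is orthogonal to the list \eqref{five} and to $v_1\mathcal N$. At a wall its incoming datum is $M\varphi_0$, with $\varphi_0\in\mathcal N$. If $T$ is the inverse of $v_1\partial_z+\nu[M]$ with zero incoming data, we have
$$
h=T\big(\un_{|v|>V}\cK_Mh\big)+h_0,\qquad|h_0|\lesssim\vv^{-k}\sqrt M .
$$
For $V$ large, $T\un_{|v|>V}\cK_M$ is a contraction both in $L^\infty_zL^{\infty,k}_v$ and in $\sqrt M\,L^\infty_zL^{\infty,k}_v$, by Appendix~\ref{appA}. Summing the Neumann series gives $|h|\lesssim\vv^{-k}\sqrt M$. So $Z:=\int v_1h^2/M$ is bounded. The term in $\varphi$ does not contribute to its derivative, and \eqref{gap} together with the orthogonality to \eqref{five} gives
$$
\partial_zZ\le-c\int\vv\frac{h^2}M\le-c|Z| .
$$
At a left wall $Z=\int v_1(h-M\varphi_0)^2/M\le0$, and at a right wall $Z\ge0$. Applying \eqref{ode} on larger and larger intervals, we get $Z=0$, hence $h=0$. This contradiction proves \eqref{claim}.

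\smallskip\noindent{\it Step 4: conclusion.}
By \eqref{aprime}, $|\delta\partial_za|\lesssim R+\eps A$, so $|\delta\mathcal R|\lesssim\eps(R+\eps A)$. We subtract the identities \eqref{CE}, integrate, and use \eqref{dwall}. This gives $\delta\mathcal G(W,J/\eps)=O(R+\eps A)$. By Lemma~\ref{lemNS}, \eqref{mass} and \eqref{claim},
$$
\eps^{-1}|\delta J|+A\lesssim R+\eps A\lesssim|\delta J|+\eps A .
$$
For small $\eps$ we conclude that $\delta J=0$ and $A=R=0$. \qed

\section{Proof of Proposition~\ref{Papriori}}\label{sec5}
If $\theta_0=\theta_1$ the result follows from Lemma~\ref{lemH}. So we may assume that $\theta_0>\theta_1$. In this section the constants depend only on these two numbers.

\subsection{The mass variable}
We use the variable $y:=\int_0^z\rho\,dz'\in[0,L]$. The equation becomes $v_1\partial_yF=\rho^{-1}Q(F,F)$. It is homogeneous of degree one, so we divide $F$ by $p$ and assume from now on that
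$$
\int v_1^2F=1,\qquad\text{whence}\qquad n^2\le\rho\quad\text{and}\quad m_2\ge1 .
$$
A Maxwellian of unit pressure has $n\approx\theta^{-1/2}$. Our main goal is thus to prove that $n\approx1$. We set
$$
n_*:=\min_{[0,L]}n>0,\qquad d:=D/\rho .
$$
Lemma~\ref{lemH} gives $q>0$ and
\begin{equation}\label{Hq}
\frac q{\theta_0}\le-H(y)\le\frac q{\theta_1}\quad\text{for all }y,\qquad\int_0^Ld\,dy\lesssim q .
\end{equation}
The emitted molecules contribute at most $1$ to the pressure, so $n\lesssim1$ at both walls. Since $q>0$, the hot wall absorbs less energy than it emits. Hence $\int|v_1|^3F\lesssim n$ there, while $1\le n\int|v_1|^3F$. Thus
\begin{equation}\label{nwall}
n(0)\approx1,\qquad n(L)\lesssim1 .
\end{equation}

For $\beta\in(0,1)$, let $\cC:=\{|v_1|\le\beta|v|\}$ and $m_k^\cC:=\int_\cC|v|^kF$. By symmetry $\int vF=0$, so $\nu[F]\ge\rho|v|$. If $v'\in\cC$, then $|v'_1|\le\beta(|v|+|v_*|)$. So \eqref{arch} gives, for $\gamma\ge0$,
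\begin{equation}\label{cone}
\partial_y\int_\cC v_1|v|^\gamma F\le2^{\gamma+2}\beta\,m_{\gamma+1}-m_{\gamma+1}^\cC .
\end{equation}

\subsection{The hottest point}
\begin{lem}\label{lemq}
If $L$ is large enough, then $q\lesssim n_*$.
\end{lem}
\begin{proof}
{\it Step 1: a Harnack inequality.}
For $\alpha\in(0,\frac12]$ to be chosen, let
$$
P:=\int v_1^2|v|^{-\alpha}F,\qquad\lambda:=\frac{m_{2-\alpha}}P,\qquad\zeta:=\frac1P\int_\cC v_1|v|^{1-\alpha}F .
$$
The inequalities of Jensen and Cauchy-Schwarz give $P\le n^\alpha$ and $\zeta^2\le\lambda$. The function $v_1|v|^{-\alpha}$ is close to a collision invariant. Indeed, with $s:=|v|+|v_*|$, each of the four velocities $w$ of a collision satisfies $|w_1|\,\big||w|^{-\alpha}-s^{-\alpha}\big|\lesssim\alpha s^{1-\alpha}$. Therefore
\begin{equation}\label{logP}
|\partial_y\log P|\le C_1\alpha\lambda
\end{equation}
with $C_1$ universal. Next $m_{2-\alpha}\le m^\cC_{2-\alpha}+\beta^{-2}P$. So \eqref{cone} with $\beta=1/16$ gives
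$$
\partial_y\zeta\le-\frac\lambda2+\beta^{-2}+C_1\alpha|\zeta|\lambda .
$$
The emitted molecules are centered Maxwellians, so $\zeta(0)\le\zeta_0$ and $\zeta(L)\ge-\zeta_0$ for a universal $\zeta_0$. We may take $\zeta_0>2/\beta$, and we then fix $\alpha$ such that $8C_1\alpha\zeta_0\le1$. Whenever $|\zeta|\le2\zeta_0$ we get
$$
\partial_y\zeta\le-\frac\lambda4+\beta^{-2},
$$
and the right-hand side is negative if $|\zeta|\ge\zeta_0$. Starting from the left wall we find $\zeta\le\zeta_0$ everywhere, and starting from the right wall $\zeta\ge-\zeta_0$. Consequently $\int_I\lambda\,dy\lesssim1+|I|$ on every interval.

Let $I$ be an interval of length $\ell\ge1$ containing a point where $n=n_*$. By \eqref{logP},
\begin{equation}\label{harn}
P\le e^{C\ell}n_*^\alpha\quad\text{on }I .
\end{equation}

\smallskip\noindent{\it Step 2: a lower bound on $m_1^2/\rho$.}
Let $\omega:=m_1^2/\rho$, so that $\omega\le m_2\le m_2^\cC+\beta^{-2}$. Let $C$ be the constant in \eqref{pov1}, and $Z:=\int v_1|v|(1-C\un_\cC)F$. For a new small $\beta$, \eqref{pov1} and \eqref{cone} give
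$$
\partial_yZ\ge\frac c2m_2-C(\omega-m_2^\cC)\ge\frac c2m_2-C\min(\omega,\beta^{-2}),\qquad Z^2\lesssim m_2 .
$$
We multiply by $\chi^2$, where $\chi(y):=\sin(\pi(y-\inf I)/\ell)$, and integrate by parts on $I$. Young's inequality gives
$$
\frac\ell2\le\int_I\chi^2m_2\,dy\lesssim\int_I\min(\omega,\beta^{-2})\,dy+\frac1\ell\,\cdotp
$$
So for $\ell$ large, $\omega\ge c_1$ on a subset of $I$ of measure at least $c_1\ell$, with $c_1>0$ universal.

\smallskip\noindent{\it Step 3: conclusion.}
By Chebyshev's inequality, this subset contains a point where $\lambda\lesssim1$ and $d\lesssim q/\ell$, with constants independent of $\ell$. H\"older's inequality gives $m_1^\alpha\omega^{1-\alpha}\le m_{2-\alpha}=\lambda P$. So at this point $m_1\le C_\ell\,n_*$, by \eqref{harn}. By \eqref{Hq} and \eqref{log3},
$$
q\le\theta_0|H|\le C_\ell\,n_*+Cq/\ell .
$$
It remains to fix $\ell$ large.
\end{proof}

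\subsection{Estimates at the local scale}
At a given point $y$ we set $F^\flat(v):=n^{-5}F(v/n)$. This function has unit pressure, and
\begin{equation}\label{flat}
n^\flat=1,\quad\rho^\flat=\frac\rho{n^2},\quad m_k^\flat=n^{k-2}m_k,\quad d^\flat=\frac dn,\quad H^\flat=\frac Hn,\quad q^\flat=nq .
\end{equation}

\begin{lem}
For every interval $I\subset[0,L]$, there holds
\begin{gather}
m_1\lesssim n+d,\qquad\sup_In\le2\inf_In+Cq(1+|I|),\label{slow}\\
\int|v_1||v|^{11}F^\flat\lesssim1,\qquad\int_Im_{12}^\flat\,dy\lesssim1+|I|,\label{tails}\\
\rho^\flat\lesssim e^{Cd^\flat}.\label{rhod}
\end{gather}
\end{lem}
\begin{proof}
The first bound uses an idea from~\cite[Lemma 3.2]{Zhu}. Since $\int|\sigma_1|\,d\sigma=\frac12$,
$$
\rho m_1\le\int Y^2d\Xi=2\int|\sigma_1|Y^2d\Xi\le4\int|\sigma_1|X^2d\Xi+4D .
$$
Exchanging the velocities before and after collision turns the last integral into
$$
\iint|v_1-v_{*1}|FF_*\,dv\,dv_*\le2\rho n .
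$$
Next $|\partial_yn|\le\rho^{-1}\int|X^2-Y^2|\,d\Xi\lesssim(m_1d)^{1/2}\lesssim(nd)^{1/2}+d$. By \eqref{Hq}, the oscillation of $n$ on $I$ is at most $C(q|I|\sup_In)^{1/2}+Cq$. This proves \eqref{slow}. With Lemma~\ref{lemq} we deduce that
\begin{equation}\label{poly}
n(y)\lesssim(1+|y-y'|)\,n(y')\quad\text{for all }y,y' .
\end{equation}

Let $k=11$. For any $\eta>0$, the inequalities of H\"older and Young give
$$
m_1m_k/\rho\le\eta\,m_{k+1}+C_\eta\,\rho\,(m_1/\rho)^{k+1}.
$$
We have $m_1\le m_1^\cC+n/\beta$. Moreover $\rho(m_1^\cC/\rho)^{k+1}\le m^\cC_{k+1}$ by Jensen's inequality, and $\rho(n/\rho)^{k+1}\le n^{1-k}$. So \eqref{pov} gives
$$
\partial_y\int v_1|v|^kF\le-c\,m_{k+1}+C_2\,m_{k+1}^\cC+C_\beta\,n^{1-k},
$$
with $c$ and $C_2$ independent of $\beta$. Let $Z:=\int v_1|v|^k(1+C_2\un_\cC)F$. For small $\beta$, \eqref{cone} yields
$$
\partial_yZ\le-\frac c2\,m_{k+1}+Cn^{1-k},\qquad|Z|\lesssim m_{k+1}.
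$$
By \eqref{nwall}, $Z(0)_+\lesssim n(0)^{1-k}$ and $Z(L)_-\lesssim n(L)^{1-k}$. By \eqref{ode} and \eqref{poly}, $|Z|\lesssim n^{1-k}$ everywhere. Integrating on unit intervals gives the second bound of \eqref{tails}. The first one follows, since $\int|v_1||v|^kF$ and its derivative are both $O(m_{k+1})$.

Finally $n^\flat=1$ implies that $\int_{|v_1|\ge1/2}v_1^2F^\flat\ge\frac12$. Since $\int|v_1|^3F^\flat\lesssim1$, the Cauchy-Schwarz inequality gives $\int_{|v_1|\ge1/2}|v_1|F^\flat\gtrsim1$. Then \eqref{log2} and \eqref{slow} show that
$$
\log\Big(1+\frac{\rho^\flat}{4m_1^\flat}\Big)\lesssim m_1^\flat+d^\flat\lesssim1+d^\flat,
$$
which proves \eqref{rhod}.
\end{proof}

\subsection{End of the proof}
{\it Step 1: the temperature.}
We claim that there is $C_0$ such that, for every $y_0$,
\begin{equation}\label{alt}
n(y_0)\ge C_0\,q\quad\Longrightarrow\quad C_0^{-1}\le n(y_0)\le C_0 .
\end{equation}
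Let $\eta:=q/n(y_0)$ be small, and let $I:=[y_0-c/\eta,y_0]\cap[0,L]$. If $c$ is small, \eqref{slow} gives $n\approx n(y_0)$ on $I$. If $0\in I$, the claim follows from \eqref{nwall}.

Otherwise $|I|=c/\eta$. By \eqref{Hq} and \eqref{tails}, there is a point of $I$ where $d^\flat\lesssim\eta^2$ and $m^\flat_{12}\lesssim1$. There $\rho^\flat\lesssim1$ by \eqref{rhod}, so Lemma~\ref{lemcoer} applies to $F^\flat$. With \eqref{rel}, it gives $|H^\flat+q^\flat/\theta^\flat|\lesssim\eta^{4/3}$ for some $\theta^\flat\approx1$. By \eqref{flat} this reads
$$
\Big|\frac Hq+\frac{n^2}{\theta^\flat}\Big|\lesssim\eta^{\frac13}.
$$
Since $-H/q\in[\theta_0^{-1},\theta_1^{-1}]$, we get $n\approx1$ if $\eta$ is small. This proves \eqref{alt}, and we may assume that $n(0)\ge C_0^{-1}$.

By Lemma~\ref{lemq}, $q\lesssim n(0)\lesssim1$. So \eqref{alt} gives $n\le\max(C_0,C_0q)\lesssim1$ everywhere. If $n_*<(2C_0)^{-1}$, then by continuity $n=(2C_0)^{-1}$ at some point. In that case \eqref{alt} forces $q\ge(2C_0^2)^{-1}$, and $n_*\gtrsim1$ by Lemma~\ref{lemq}. We have proved that $n\approx1$ on $[0,L]$.

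\smallskip\noindent{\it Step 2: the density.}
Let $A:=\max\rho=\rho(y_0)\gtrsim1$. Since $\nu[F]\ge n/2\gtrsim1$, Duhamel's formula and \eqref{carl1} give
\begin{equation}\label{marg}
\int F\,dv_\perp\lesssim A^2 .
\end{equation}
So the velocities with $|v_1|\le\delta:=c/A$ contribute at most $A/2$ to $\rho(y_0)$, if $c$ is small.

Let $\ell\in(0,\frac12)$. By \eqref{Hq} and \eqref{rhod}, every interval of length $\ell$ contains a point where $\rho\le C_\ell$. So $y_0$ lies in an interval $I$, of length at most $2\ell$, whose ends are such points or walls. The density of the molecules entering $I$ is at most $C_\ell$ at each end. By \eqref{arch},
$$
\int_{|v_1|\ge\delta}\frac{Q^+(F,F)}{|v_1|}\le\delta^{-\frac12}\int\frac{Q^+(F,F)}{|v_1|^{1/2}}\lesssim\delta^{-\frac12}\iint(|v|+|v_*|)^{\frac12}FF_*\,dv\,dv_*\lesssim\delta^{-\frac12}\rho^{\frac32}m_1^{\frac12}.
$$
We integrate the equation from the ends of $I$ to $y_0$ and drop the loss term. Since $\int_Im_1\,dy\lesssim1$ by \eqref{slow}, we obtain
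$$
\frac A2\le2C_\ell+C\Big(\frac A\delta\Big)^{\frac12}\int_Im_1^{\frac12}\,dy\le2C_\ell+CA\sqrt\ell .
$$
Choosing $\ell$ small gives $A\lesssim1$. Then \eqref{marg}, \eqref{tails} and \eqref{hold} bound $\int\vv^2F$. Both half fluxes equal $n/2$, so the normalized solution satisfies \eqref{UK}. Its density is comparable to one, so the mass constraint gives $p\approx1$ for the original solution. Proposition~\ref{Papriori} is proved. \qed

\appendix
\section{Results on the linearized Boltzmann operator}\label{appA}
Let $M=M_a$ with $a$ in a compact set, and $\cK_Mh:=2Q^+(M,h)-M\nu[h]$. We use two classical facts, for which we refer to~\cite{CIP,Glassey}. First, $\cL_M$ is self-adjoint in $L^2(M\,dv)$ and
\begin{equation}\label{gap}
\int\varphi\,\cL_M\varphi\,M=\frac14\int(\varphi'+\varphi'_*-\varphi-\varphi_*)^2MM_*\,d\Xi\gtrsim\int\vv(\varphi-\Pi_M\varphi)^2M .
\end{equation}
Second, $f\mapsto M^{-1/2}\cK_M(M^{1/2}f)$ is bounded on $L^2$, from $L^2$ to $L^\infty$, and from $L^{\infty,k}_v$ to $L^{\infty,k+1}_v$ for $k\ge0$. The next two lemmas concern polynomial weights, and follow the ideas of~\cite{AEP,GMM}.

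\begin{lem}\label{lemK}
For $k$ large there is $V$ such that $|\cK_Mh|\le\frac14\nu[M]\vv^{-k}\|h\|_k$ for $|v|\ge V$. If $h_j\to0$ weakly-$*$ in $L^{\infty,k}_v$, then $\cK_Mh_j\to0$ locally uniformly in $(a,v)$.
\end{lem}
\begin{proof}
By \eqref{carl}, the kernel of $Q^+(M,\cdot)$ at $(v,v+s\omega)$, with $\omega\in\Sp^2$ and $s\in\R$, is a multiple of $|s|^{-1}\exp(-((v-u)\cdot\omega)^2/2\theta)$. After multiplication by $\langle v+s\omega\rangle^{-k}$, it is a continuous function of $(a,v)$ with values in $L^1$. This gives the second assertion.

Let $|v|\to\infty$. The directions with $|v\cdot\omega|\ge|v|^{1/2}$ give an exponentially small contribution. For the others
$$
\int_\R|s|\langle v+s\omega\rangle^{-k}ds=\Big(\frac2{k-2}+o(1)\Big)|v|^{2-k},
$$
and the integral of the Gaussian factor over $\Sp^2$ is $O(1/|v|)$. So $|\cK_Mh|\le(C/k+o(1))\vv^{1-k}\|h\|_k$, with $C$ independent of $k$.
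\end{proof}

\begin{lem}\label{leminv}
For $k$ large, $\cL_M+\Pi_M$ is an isomorphism from $L_v^{\infty,-k}$ onto $L_v^{\infty,-k-1}$, and its inverse is a smooth function of $a$.
\end{lem}
\begin{proof}
We write $\cL_M=\nu[M]-\cK^*$, where $\cK^*\varphi=M^{-1}\cK_M(M\varphi)$. By \eqref{pov0},
$$
|\cK^*\varphi|\le\Big(\frac Ck+o(1)\Big)\vv^{k+1}\|\varphi\|_{-k}\quad\text{as }|v|\to\infty .
$$
So for $k$ and $V$ large, $\un_{|v|>V}\nu[M]^{-1}\cK^*$ is a contraction both in $L^{\infty,-k}_v$ and in $L^2(M\,dv)$. Given $f\in L_v^{\infty,-k-1}$, the equation $(\cL_M+\Pi_M)\varphi=f$ has a unique solution in $L^2(M\,dv)$ by \eqref{gap}. It is locally bounded, by the $L^2$--$L^\infty$ estimate above. Hence $\varphi-\un_{|v|>V}\nu[M]^{-1}\cK^*\varphi$ belongs to $L^{\infty,-k}_v$, and so does $\varphi$ by the Neumann series. Finally $\cL_M$ is linear in $M$ and $\Pi_M$ has finite rank, so both are smooth in $a$ in operator norm.
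\end{proof}

\section{Results on the limit equation}\label{appB}
We use the unknown $W=(\mu_0u,\kappa_0\theta+\frac{\mu_0}2|u|^2)$, whose values at the walls are denoted by $W_0$ and $W_1$. For $W\in C([0,1],\R^3)$ with $\theta>0$, and for $\cJ\in\R^3$, we set
$$
\mathcal G(W,\cJ):=\Big(W(\cdot)+\cJ\int_0^\cdot\theta^{-\frac12}dx,\ W(1)\Big)\in C([0,1],\R^3)\times\R^3 .
$$
The equations for $(\bar u,\bar\theta)$ in \eqref{NSF} read $\mathcal G(\bar W,\bar\cJ)=(W_0,W_1)$, where $\bar\cJ=-\bar\theta^{1/2}\partial_x\bar W$ is the main term in \eqref{laws}.

\begin{lem}\label{lemNS}
System \eqref{NSF} has a unique solution. If $W$ takes its values in a fixed compact subset of $\{\theta>0\}$, then
$$
\|W-\bar W\|_{L^\infty}+|\cJ-\bar\cJ|\lesssim\|\mathcal G(W,\cJ)-(W_0,W_1)\| .
$$
For any two pairs close enough to $(\bar W,\bar\cJ)$,
$$
\|W-\tilde W\|_{L^\infty}+|\cJ-\tilde\cJ|\lesssim\|\mathcal G(W,\cJ)-\mathcal G(\tilde W,\tilde\cJ)\| .
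$$
\end{lem}
\begin{proof}
Let $e:=\|\mathcal G(W,\cJ)-(W_0,W_1)\|$, $\ell:=\int_0^1\theta^{-1/2}dx$ and $s(x):=\ell^{-1}\int_0^x\theta^{-1/2}dx'$. Then $W=W_0-\ell\cJ s+O(e)$. Taking $x=1$ gives $\ell\cJ=W_0-W_1+O(e)$. Hence $u=U_0+s(U_1-U_0)+O(e)$ and $\theta=\Theta(s)+O(e)$, where
$$
\Theta(s):=(1-s)\theta_0+s\theta_1+\frac{\mu_0}{2\kappa_0}|U_1-U_0|^2s(1-s)>0 .
$$
Since $dx=\ell\sqrt\theta\,ds$, we get $x=\ell\int_0^{s(x)}\sqrt\Theta\,ds+O(e)$. This determines $\ell$, and then $s(x)$, up to $O(e)$. For $e=0$ these formulas define the unique solution, and in general they give the first estimate.

That estimate shows that the differential of $\mathcal G$ at $(\bar W,\bar\cJ)$ is bounded from below. Since $\mathcal G$ is of class $C^1$, the second estimate follows.
\end{proof}

\end{document}
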